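\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\waste}{\operatorname{waste}}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{Optimal Distributed Colouring of Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\DontPrintSemicolon
\maketitle

\begin{abstract}
Given a network with $n$ vertices and arboricity $\alpha$, we show how to colour it with $\lfloor(2+\eps)\alpha\rfloor+1$ colours in $O(\log n)$ rounds of the CONGEST model, with high probability, for every $\alpha$ and every constant $\eps>0$. More generally, we obtain $K\alpha$ colours in $O(\log_K n)$ rounds for all $3\le K\le n$, and we prove that $\Omega(\log_K(n/\alpha))-O(1)$ rounds are necessary, even in the LOCAL model.

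Hence the randomised round complexity of $O(\alpha)$ colouring is $\Theta(\log n)$ whenever $\alpha\le n^{0.99}$. For general $\alpha$, the previous algorithms needed either $O(\alpha\log\alpha)$ colours or $O(\log n\cdot\min\{\log\alpha,\log\log n\})$ rounds, and the previous lower bound was $\Omega(\log_\alpha n)$. Our starting point is an idea of Christiansen, Nowicki and Rotenberg from dynamic colouring: the order in which vertices decide can be used to remove the dependencies caused by shared out-neighbours.
\end{abstract}

\section{Introduction and Related Work}

A proper colouring of a graph $G=(V,E)$ gives each vertex a colour so that the two ends of every edge differ. In the distributed version of the problem, $G$ is a communication network and each vertex must find its own colour. Two resources matter: the number of colours and the number of communication rounds. We determine the trade-off between them for sparse graphs.

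\paragraph{Colouring sparse graphs}
The \emph{arboricity} $\alpha$ of $G$ is the least number of forests into which $E$ can be partitioned. Every subgraph of $G$ has a vertex of degree below $2\alpha$, so $2\alpha$ colours suffice, however large the maximum degree is. The clique on $2\alpha$ vertices shows that this cannot be improved. The natural target for a distributed algorithm is therefore $O(\alpha)$ colours, and ideally $(2+\eps)\alpha$.

\paragraph{The LOCAL and CONGEST models}
In the LOCAL model~\cite{Lin92}, vertices have distinct $O(\log n)$-bit identifiers and work in synchronous rounds. In a round, each vertex may send a message to each neighbour. The CONGEST model limits messages to $O(\log n)$ bits. We assume that all vertices know $n$ and an upper bound $\alpha$ on the arboricity, and we do not require $G$ to be connected.

\paragraph{What can be done in logarithmic time}
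Linial~\cite{Lin92} proved that colouring trees with a constant number of colours takes $\Omega(\log n)$ rounds. For $O(\alpha)$ colours, his argument gives $\Omega(\log_\alpha n)$. Barenboim and Elkin~\cite{BE10} gave deterministic algorithms that use $O(\alpha^2)$ colours in $O(\log n)$ rounds, or $\lfloor(2+\eps)\alpha\rfloor+1$ colours in $O(\alpha\log n)$ rounds. In their monograph~\cite{BE13}, they asked whether logarithmic time is compatible with far fewer than $\alpha^2$ colours.

The closest earlier work is by Ghaffari and Lymouri~\cite{GL17}, who used randomisation to obtain
\begin{itemize}
\item $O(\alpha\log\alpha)$ colours in $O(\log n)$ rounds,
\item $(2+\eps)\alpha$ colours in $O(\log n\cdot\min\{\log\alpha,\log\log n\})$ rounds, and
\item $(2+\eps)\alpha$ colours in $O(\log n)$ rounds, provided that $\alpha=\tilde\Omega(\log n)$.
\end{itemize}
To our knowledge, it has remained open whether $O(\alpha)$ colours and $O(\log n)$ rounds can be had together for all $\alpha$. The difficult case is when $\alpha$ is unbounded but smaller than $\log n$. An event whose probability depends only on $\alpha$ must then be expected to occur somewhere in the graph.

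\paragraph{Limiting dependence by an order}
Christiansen, Nowicki and Rotenberg~\cite{CNR23} met the same difficulty in dynamic graphs. They orient the edges with out-degree $O(\alpha)$ and let each vertex run a random experiment against its out-neighbours. In-degrees are unbounded, so one unlucky set of vertices can spoil arbitrarily many experiments at once.

Their remedy is to exploit the order in which vertices decide. If the head of an edge decides first, the tail can adapt to its choice. Only the remaining edges, which they call \emph{unfortunate}, carry any risk. They arrange for every vertex to have $O(\alpha)$ unfortunate in-edges, and then bound the damage by counting along out-edges. Their order comes from a sequence of queries, and they point out that the technique has no direct distributed counterpart. We supply one.

\subsection{Our Results}

We prove three results:
\begin{itemize}
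\item a CONGEST algorithm that uses $\lfloor(2+\eps)\alpha\rfloor+1$ colours and $O(\eps^{-3}\log n)$ rounds, for all $\alpha$ and all $0<\eps\le1$ (Theorem~\ref{thm:main});
\item a CONGEST algorithm that uses $K\alpha$ colours and $O(\log_K n)$ rounds, for all $\alpha$ and all $3\le K\le n$ (Theorem~\ref{thm:tradeoff});
\item a lower bound of $\frac1{36}\log_K(n/\alpha)-3$ rounds for $K\alpha$ colours in the randomised LOCAL model (Theorem~\ref{thm:lower}).
\end{itemize}
Both algorithms are randomised and succeed with high probability.

\paragraph{Strengths and limitations}
The constants in these bounds do not depend on $\alpha$. For constant $\eps$ and $\alpha\le n^{0.99}$, the first algorithm is optimal in colours up to the factor $1+\eps/2$ and one extra colour, and optimal in rounds up to a constant factor. In the same range of $\alpha$, the other two results give the whole trade-off up to constants. The deterministic form of the question of Barenboim and Elkin is not answered here, and we have not optimised the dependence on $\eps$.

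\subsection{Overview of Techniques}

This overview is informal. As in~\cite{BE10}, we first split the vertices into $L=O(\log n)$ layers, so that each vertex has at most $d\approx2\alpha$ neighbours in its own and higher layers. Edges point upwards. A random partition reduces the problem to $d=O(\log n)$.

The usual next step is to colour the layers one after another. To finish in $O(\log n)$ rounds, this would require colouring a layer in $O(1)$ rounds on average. We instead order the \emph{decisions about each colour}. The colours are offered in consecutive \emph{slots}, and a layer may start on slot $j$ as soon as the higher layers have finished slot $j$. If each layer spends $O(1)$ rounds on each slot, the layers form a pipeline and the total time is $O(L+d)$.

On an edge between layers, the tail waits for the decision of the head. We call such an edge \emph{tight}. It costs the tail at most one colour, however unlucky the head has been. Inside a layer we cannot afford to wait. There, a vertex \emph{bids} for the current colour at random and withdraws if an out-neighbour also bids. These \emph{loose} edges play the role of the unfortunate edges of~\cite{CNR23}. As there, each vertex has few of them coming in.

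Higher layers may block any $d$ slots of a vertex, so a fixed schedule of bids is not safe. We let each vertex halve its bidding rate after a slot in which a loose out-neighbour bid, and double it after a quiet slot. Rules of this kind come from algorithms for maximal independent set~\cite{SJX13,Gha16}. The property we need is that a vertex makes only $O(1)$ bids in total, with an exponential tail, whatever the rest of the graph does. After splitting each layer into constantly many parts, a vertex therefore wastes more than $\eps d$ slots only with probability $e^{-\Omega(\eps d)}$.

Such vertices do occur, and there is no room for a spare palette to colour them from. So a vertex that has wasted too many slots turns its loose edges tight. This guarantees it a colour, but delays the pipeline. Making all its edges tight at once would lose a factor $\log d$ in our analysis, because one unlucky event can create a waiting chain of length about $d$. We therefore tighten the edges in two steps. The delay is then bounded by tracing a late message back to its causes, as in the delay sequence arguments of packet routing~\cite{Upf84}.

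\subsection{Further Related Work}

\paragraph{Distributed algorithms}
Deterministically, $\alpha^{1+\eta}$ colours, up to a constant factor, can be found in $O(\log\alpha\log n)$ rounds for constant $\eta>0$~\cite{BE11}, and $(2+\eps)\alpha$ colours in $O(\log^3\alpha\log n)$ rounds~\cite{GK21}. Exactly $2\alpha$ colours, for $\alpha\ge2$, can be found in $O(\alpha^4\log^3n)$ rounds~\cite{ABBE19}. Randomised trade-offs for very large palettes appear in~\cite{KP11}. Fast algorithms for colouring in terms of the maximum degree, such as~\cite{SW10,CLP18,FK26}, can be run on one layer at a time, but their guarantees are not constant per layer.

\paragraph{Other models}
Following~\cite{CNR23}, Ghaffari and Grunau~\cite{GG24} maintained an implicit $O(\alpha)$ colouring of a dynamic graph in polylogarithmic worst-case time. They also obtained $O(\alpha\log\log n)$ colours in $\operatorname{poly}(\log\log n)$ rounds of massively parallel computation~\cite{GG26}.

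\section{Preliminaries}

A \emph{$d$-layering with $L$ layers} is a map $\ell\colon V\to\{1,\dots,L\}$ such that every vertex $u$ has at most $d$ neighbours $x$ with $\ell(x)\ge\ell(u)$. We call these the \emph{up-neighbours} of $u$. Each layer induces a graph of maximum degree at most $d$. All algorithms in this section run in the CONGEST model.

\begin{theorem}[\cite{BE10}]\label{thm:layer}
Let $G$ have arboricity at most $\alpha$, and let $d\ge2\alpha$ be an integer. A $d$-layering with $L=O\bigl(1+\log n/\log\frac{d+1}{2\alpha}\bigr)$ layers can be computed deterministically in $O(L)$ rounds.
\end{theorem}

The algorithm repeatedly removes all vertices of degree at most $d$. At most a $2\alpha/(d+1)$ fraction of the remaining vertices survive each step.

\begin{theorem}[\cite{Kuh09,BEK14}; see also~\cite{Mau21}]\label{thm:defective}
Let a graph have maximum degree at most $\Delta$. The following can be computed deterministically.
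\begin{enumerate}
\item For any integer $p\ge1$, a colouring with $O(p^2)$ colours in which each vertex has at most $\Delta/p$ neighbours of its own colour, in $O(\log^*n)$ rounds.
\item A proper colouring with $\Delta+1$ colours, in $O(\Delta+\log^*n)$ rounds.
\end{enumerate}
\end{theorem}

\begin{corollary}[\cite{BE10}]\label{cor:small}
Given a $d$-layering with $L$ layers, where $d\ge1$, a proper $(d+1)$-colouring can be computed in $O(dL+\log^*n)$ rounds.
\end{corollary}
\begin{proof}
Give every layer an auxiliary proper $(d+1)$-colouring, in parallel. Then visit the layers from the top, and within a layer visit the auxiliary colours one by one. When a vertex is visited, only its up-neighbours can have final colours, so one of $d+1$ colours is free.
\end{proof}

\subsection{Tools for Randomised Algorithms}

A random partition lowers $d$ at a small cost in colours. This standard step is also used in~\cite{GL17,CNR23}. Its proof is in Appendix~\ref{app:reduction}.

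\begin{lemma}\label{lem:reduction}
Let $\ell$ be a $d$-layering of $G$. Put each vertex independently into one of $q$ classes, uniformly at random, and let $G'$ keep only the edges inside classes.
\begin{enumerate}
\item For $0<\delta\le1$, the map $\ell$ is a $\lfloor(1+\delta)d/q\rfloor$-layering of $G'$, except with probability at most $n\exp(-\delta^2d/(3q))$.
\item For an integer $D\ge1$, the map $\ell$ is a $D$-layering of $G'$, except with probability at most $n\,(ed/(qD))^D$.
\end{enumerate}
A proper colouring of $G'$ with $P$ colours gives a proper colouring of $G$ with $qP$ colours.
\end{lemma}

\subsection{Further notation}

Throughout, $n\ge2$ and $c\ge1$ is an arbitrary constant. \emph{With high probability} means with probability $1-O(n^{-c})$. Hidden constants may depend on $c$, but on nothing else. An edge oriented from $u$ to $x$ is written $u\to x$, and $x$ is then an \emph{out-neighbour} of $u$.

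\section{Randomised $(2+\eps)\alpha$ colouring}\label{s:main}

This section proves our main result.

\begin{theorem}\label{thm:main}
For every $0<\eps\le1$ there is a randomised CONGEST algorithm that, with high probability, properly colours any $n$-vertex graph of arboricity at most $\alpha$ with $\lfloor(2+\eps)\alpha\rfloor+1$ colours in $O(\eps^{-3}\log n)$ rounds.
\end{theorem}

The theorem follows from an algorithm whose running time is additive, rather than multiplicative, in $L$ and $d$.

\begin{proposition}\label{prop:pipeline}
Let $0<\delta\le1$ and $d\ge2$. Given a $d$-layering with $L$ layers, there is a randomised CONGEST algorithm that always finds a proper colouring with at most $(1+\delta)d+1$ colours. With high probability it takes
\[
O\bigl(\delta^{-2}L+d+\log_dn+\log^*n\bigr)
\]
rounds.
\end{proposition}

Let $C_0$ be a large absolute constant. If $d<C_0/\delta^2$, the proposition follows from Corollary~\ref{cor:small}. We therefore assume that $d\ge C_0/\delta^2$, and set
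\[
w=\lfloor\delta d/3\rfloor,\qquad P=d+3w+1,\qquad\Lambda=\ln(2d).
\]
The palette is $\{1,\dots,P\}$, and $P\le(1+\delta)d+1$.

\subsection{Description of the algorithm}

\paragraph{Tiers and cells}
Apply Theorem~\ref{thm:defective}(1) to every layer with $p=\lceil88d/w\rceil=O(1/\delta)$, and call the resulting colouring $f_1$. A \emph{tier} is the set of vertices with a given value of $(\ell,f_1)$. There are $L_1=O(\delta^{-2}L)$ tiers, and each induces a graph of maximum degree at most $w/88$.

Apply the same theorem to every tier with $p=\lceil50\Lambda\rceil$. This gives a colouring $f_2$ with $M=O(\Lambda^2)$ colours. A \emph{cell} is the set of vertices with a given value of $(\ell,f_1,f_2)$. Since $\delta d\ge\sqrt{C_0d}$ and $M\Lambda=O(\log^3d)$, we can choose $C_0$ so that
\begin{equation}\label{eq:w}
w\ge4096\,M\Lambda .
\end{equation}
Let $N_1[u]$ consist of $u$ and its neighbours in the same tier. Let $N_2[u]$ consist of $u$ and its neighbours in the same cell. By~\eqref{eq:w},
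\begin{equation}\label{eq:N}
|N_1[u]|\le\frac w{88}+1\le\frac w{44},
\qquad
|N_2[u]|\le\frac w{4400\Lambda}+1\le b:=\frac w{2048\Lambda}.
\end{equation}

The \emph{key} of $u$ is $(\ell(u),f_1(u),f_2(u),\mathrm{ID}(u))$. Orient every edge towards the endpoint with the lexicographically larger key. This orientation is acyclic. Every out-neighbour is an up-neighbour, so out-degrees are at most $d$. The whole set-up takes $O(\log^*n)$ rounds.

\paragraph{Rates and modes}
An uncoloured vertex $u$ stores a \emph{rate} $\rho(u)$, initially $1/2$, and a counter $\waste(u)$, initially $0$. Its \emph{mode} is
\[
0\ \text{ if }\waste(u)<w,\qquad
1\ \text{ if }w\le\waste(u)<3w,\qquad
2\ \text{ if }\waste(u)\ge3w.
\]
At the start of a slot, we classify the edges between uncoloured vertices. Such an edge is \emph{loose} if
\begin{itemize}
\item its ends are in the same tier and both are in mode $0$, or
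\item its ends are in the same cell and neither is in mode $2$.
\end{itemize}
Otherwise it is \emph{tight}. The classification stays fixed during the slot. We speak of loose and tight out-neighbours accordingly. Vertices coloured in earlier slots take no further part.

\paragraph{The colouring process}
We first describe the process sequentially. For $j=1,\dots,P$, go through the uncoloured vertices in decreasing order of key, and run Algorithm~\ref{alg:slot} on each. The out-neighbours of $u$ are thus handled before $u$.

\begin{algorithm}[ht]
\lIf{a tight out-neighbour of $u$ takes colour $j$}{$u$ is \emph{blocked}; \Return}
$u$ \emph{bids} with probability $\rho(u)$ in modes $0$ and $1$, and with probability $1$ in mode $2$\;
\uIf{a loose out-neighbour of $u$ bids in slot $j$}{
  $\rho(u)\gets\rho(u)/2$;\quad $\waste(u)\gets\waste(u)+1$\;
}
\uElseIf{$u$ bids}{
  $u$ takes colour $j$\;
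}
\Else{
  $\rho(u)\gets\min\{2\rho(u),1/2\}$;\quad $\waste(u)\gets\waste(u)+1$\;
}
\caption{Slot$(u,j)$}\label{alg:slot}
\end{algorithm}

If $u$ is not blocked, we call the slot \emph{crowded} for $u$ when a loose out-neighbour bids, and \emph{clear} otherwise. Whether $u$ is blocked, and whether the slot is crowded or clear, does not depend on the coin of $u$ in that slot.

\paragraph{Distributed implementation}
For each slot $j$ that it starts uncoloured, $u$ sends two messages to its neighbours. The \emph{bid message} says whether $u$ bids; a blocked vertex does not bid. The \emph{outcome message} says whether $u$ takes colour $j$, and gives its new mode. Each message has a set of \emph{prerequisites}.
\begin{itemize}
\item The bid message of $u$ for slot $j$ requires the outcome messages for slot $j-1$ of $u$ and of those out-neighbours that took part in slot $j-1$. These tell $u$ which out-edges are now tight. It also requires the outcome messages for slot $j$ of all tight out-neighbours.
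\item The outcome message of $u$ for slot $j$ requires the bid messages for slot $j$ of $u$ and of all its loose out-neighbours.
\end{itemize}
A message without prerequisites is sent in round $1$. Any other message is sent one round after the last of its prerequisites.

The prerequisites contain everything that Algorithm~\ref{alg:slot} reads, and they come earlier in the sequential process. Hence every message is eventually sent, and the result is that of the sequential process run with the same coins. A vertex sends at most one message per round. Messages have $O(1)$ bits, since the slot number is implied by their order.

\subsection{Analysis}

We establish correctness first. We then bound the number of bids, deduce that the higher modes are rare on every directed path, and finally bound the number of rounds.

\begin{lemma}\label{lem:correct}
For every outcome of the coins, all vertices are coloured by the end of slot $P$, and the colouring is proper.
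\end{lemma}
\begin{proof}
Let $u\to x$ be an edge, and suppose that $x$ takes colour $j$ in a slot that $u$ starts uncoloured. If the edge is tight, then $u$ is blocked. If it is loose, then $u$ is blocked or the slot is crowded for $u$, because $x$ bid. In no case does $u$ take colour $j$.

Each out-neighbour takes only one colour, so $u$ is blocked in at most $d$ slots. In every other slot, $u$ takes the colour or increases $\waste(u)$. In mode $2$ it has no loose edges and always bids, so it takes the colour unless it is blocked. Thus $u$ passes at most $d+3w<P$ slots without taking a colour.
\end{proof}

\paragraph{Bounding the number of bids}
Call a slot \emph{idle} for $u$ if it is clear, $u$ has rate $1/2$, and $u$ does not bid. Let $R(u)$ be the number of bids of $u$ plus the number of its idle slots, counting only slots in which $u$ is in mode $0$ or $1$. Entering a higher mode requires large values of $R$ nearby.

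\begin{lemma}\label{lem:witness}
For $i\in\{1,2\}$, if $u$ ever reaches mode $i$, then $\sum_{x\in N_i[u]}R(x)\ge w/2$.
\end{lemma}
\begin{proof}
At any time, let $X$ be the number of crowded slots of $u$ so far, and $Z$ the number of idle slots. Every other wasted slot doubles the rate. The rate starts at its maximum and is halved only in crowded slots, so there are at most $X$ doublings. Therefore
\[
\waste(u)\le2X+Z\le2X+R(u).
\]
Charge each crowded slot of $u$ to a bid made in that slot by a loose out-neighbour $x$. This bid is counted in $R(x)$, because $x$ is not in mode $2$. We have $x\in N_1[u]\setminus\{u\}$, and if $u$ is in mode $1$ then $x\in N_2[u]\setminus\{u\}$.

When $u$ reaches mode $1$, this gives $w\le2\sum_{x\in N_1[u]}R(x)$. When $u$ reaches mode $2$, at most $w$ of its crowded slots were spent in mode $0$. Hence $3w\le2w+2\sum_{x\in N_2[u]}R(x)$.
\end{proof}

The variables $R(u)$ are far from independent. The next lemma shows that they nevertheless satisfy the moment bound that independent variables with exponential tails would satisfy.

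\begin{lemma}\label{lem:mgf}
For all fixed weights $\theta\colon V\to[0,1]$,
\[
\E\exp\Bigl(\frac18\sum_{u\in V}\theta(u)R(u)\Bigr)\le\exp\Bigl(\frac{11}8\sum_{u\in V}\theta(u)\Bigr).
\]
\end{lemma}
\begin{proof}
Follow the sequential process, and regard $R(u)$ as a running count. Define the potential $\phi(u)=9+4\rho(u)$ while $u$ is uncoloured and in mode $0$ or $1$. Otherwise let $\phi(u)=0$. Initially $R(u)+\phi(u)=11$.

Consider one call Slot$(u,j)$, and condition on all earlier calls. Only $R(u)$ and $\phi(u)$ can change. Let $Y$ be the change in their sum. We claim that $\E e^{Y/8}\le1$. If $u$ is blocked or in mode $2$, then $Y=0$. Otherwise, write $\rho\le1/2$ for the current rate. The conditioning determines whether the slot is crowded or clear, and $u$ bids with probability $\rho$ in both cases. Entering mode $2$ only lowers the potential further, so we may ignore it.

\emph{The slot is crowded.} The potential falls by $2\rho$, and $R(u)$ grows by $1$ with probability $\rho$. So
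\[
\E e^{Y/8}\le e^{-\rho/4}\bigl(1+\rho(e^{1/8}-1)\bigr)\le\exp\bigl(\rho(e^{1/8}-1-\tfrac14)\bigr)\le1 .
\]

\emph{The slot is clear.} If $u$ bids, it is coloured, and $Y=1-9-4\rho\le-8$. If it does not bid and $\rho<1/2$, the rate doubles and $Y\le4\rho$. If it does not bid and $\rho=1/2$, the slot is idle and $Y\le1\le4\rho$. So
\[
\E e^{Y/8}\le\frac\rho e+(1-\rho)e^{\rho/2}\le\frac\rho e+e^{-\rho/2}\le\frac\rho e+1-\frac\rho2+\frac{\rho^2}8\le1+\rho\Bigl(\frac1e-\frac7{16}\Bigr)\le1 .
\]

This proves the claim. By Jensen's inequality, $\E e^{\theta(u)Y/8}\le(\E e^{Y/8})^{\theta(u)}\le1$. Hence
\[
\exp\Bigl(\frac18\sum_{u}\theta(u)\bigl(R(u)+\phi(u)\bigr)\Bigr)
\]
is a supermartingale over the finitely many calls. The lemma follows because $\phi\ge0$.
\end{proof}

\paragraph{Higher modes on directed paths}
We combine the last two lemmas with Markov's inequality.

\begin{lemma}\label{lem:tail}
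Let $A$ be a fixed set of vertices.
\begin{enumerate}
\item If the vertices of $A$ lie in distinct tiers, then they all reach mode $1$ with probability at most $\exp(-128M\Lambda|A|)$.
\item The vertices of $A$ all reach mode $2$ with probability at most $\exp(-64\Lambda|A|)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The sets $N_1[u]$ for $u\in A$ are disjoint. Let $\theta$ be the indicator of their union. By~\eqref{eq:N}, $\sum_x\theta(x)\le|A|w/44$. By Lemma~\ref{lem:witness}, the event implies $\sum_x\theta(x)R(x)\ge|A|w/2$. By Lemma~\ref{lem:mgf} and~\eqref{eq:w}, its probability is at most
\[
\exp\Bigl(|A|\Bigl(\frac{11}8\cdot\frac w{44}-\frac w{16}\Bigr)\Bigr)=\exp\Bigl(-\frac{|A|w}{32}\Bigr)\le\exp(-128M\Lambda|A|).
\]

(2) Let $\theta(x)=|\{u\in A:x\in N_2[u]\}|/b$. Since $x\in N_2[u]$ if and only if $u\in N_2[x]$, we get from~\eqref{eq:N} that $\theta(x)\le1$ and $\sum_x\theta(x)\le|A|$. By Lemma~\ref{lem:witness}, the event implies
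\[
\sum_x\theta(x)R(x)\ge\frac{|A|w}{2b}=1024\Lambda|A|.
\]
By Lemma~\ref{lem:mgf}, its probability is at most $\exp\bigl(|A|(\frac{11}8-128\Lambda)\bigr)\le\exp(-64\Lambda|A|)$.
\end{proof}

Fix the least even integer $T$ with
\begin{equation}\label{eq:T}
T\ge3(P+L_1)\qquad\text{and}\qquad T\ge(c+2)\frac{\ln n}{\Lambda}.
\end{equation}
For a directed path $Q$, let $k_1(Q)$ be the number of tiers that contain a vertex of $Q$ reaching mode $1$. Let $k_2(Q)$ be the number of vertices of $Q$ that reach mode $2$.

\begin{lemma}\label{lem:paths}
With probability at least $1-n^{-c}$, every directed path $Q$ with at most $T$ vertices has $k_1(Q)<T/(16M)$ and $k_2(Q)<T/32$.
\end{lemma}
\begin{proof}
The orientation is fixed before any coin is tossed. There are at most $nd^T$ such paths, and each has at most $2^T$ subsets of vertices. If the first bound fails, some such subset $A$, of size at least $T/(16M)$ and with its vertices in distinct tiers, reaches mode $1$ entirely. If the second fails, some such subset of size at least $T/32$ reaches mode $2$ entirely. By Lemma~\ref{lem:tail}, each of these events has probability at most $e^{-2\Lambda T}$ for a fixed $A$. As $e^\Lambda=2d$, the total probability is at most
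\[
2n(2d)^Te^{-2\Lambda T}=2ne^{-\Lambda T}\le2n^{-c-1}\le n^{-c}.\qedhere
\]
\end{proof}

\paragraph{The number of rounds}
A late message can only be caused by a directed path with many tight edges.

\begin{lemma}\label{lem:time}
If the conclusion of Lemma~\ref{lem:paths} holds, then all messages are sent before round $T$.
\end{lemma}
\begin{proof}
Suppose not. A message sent in a round $t>1$ has a prerequisite sent in round $t-1$. Tracing back, we find messages $m_1,\dots,m_T$, where $m_t$ is sent in round $t$ and is a prerequisite of $m_{t+1}$.

The sender of $m_t$ is the sender of $m_{t+1}$ or one of its out-neighbours. List the senders from $m_T$ down to $m_1$, and drop consecutive repetitions. Since the orientation is acyclic, the result is a directed path $Q$ with at most $T$ vertices.

The prerequisites of bid messages are outcome messages, and vice versa. Every outcome message has a prerequisite, so $m_1$ is a bid message. Hence each of the $T/2-1$ pairs $(m_{2i},m_{2i+1})$ consists of an outcome message followed by a bid message. Slot numbers never decrease along the sequence, so at most $P-1$ of these pairs pass to a new slot. Each remaining pair uses its own edge of $Q$, and this edge is tight in the slot of the pair. Thus at least $T/2-P$ edges of $Q$ are tight in some slot.

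We now count these edges from above. Keys increase along $Q$.
\begin{itemize}
\item Fewer than $L_1$ edges of $Q$ join different tiers.
\item A tight edge between different cells of one tier has an end that reaches mode $1$. Within each tier, $Q$ changes cell fewer than $M$ times. So there are at most $Mk_1(Q)<T/16$ such edges.
\item A tight edge inside a cell has an end that reaches mode $2$. So there are at most $2k_2(Q)<T/16$ such edges.
\end{itemize}
Together, $T/2-P<L_1+T/8$. This gives $T<\frac83(P+L_1)$, contradicting~\eqref{eq:T}.
\end{proof}

\subsection{Combining everything}

\begin{proof}[Proof of Proposition~\ref{prop:pipeline}]
The case $d<C_0/\delta^2$ was handled by Corollary~\ref{cor:small}. Otherwise, Lemma~\ref{lem:correct} gives a proper colouring with $P\le(1+\delta)d+1$ colours. The set-up takes $O(\log^*n)$ rounds. By Lemmas~\ref{lem:paths} and~\ref{lem:time}, the remainder takes at most $T=O(d+\delta^{-2}L+\log_dn)$ rounds with high probability.
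\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta=\eps/10$, $d=\lfloor(2+\delta)\alpha\rfloor$ and $D=6(c+2)\delta^{-2}\ln n$. Since $(d+1)/(2\alpha)>1+\delta/2$, Theorem~\ref{thm:layer} gives a $d$-layering with $L=O(\delta^{-1}\log n)$ layers.

If $d\le D$, apply Proposition~\ref{prop:pipeline} directly. It uses at most $(1+\delta)(2+\delta)\alpha+1\le(2+\eps)\alpha+1$ colours.

If $d>D$, apply Lemma~\ref{lem:reduction}(1) with $q=\lceil d/D\rceil$. Then $D/2\le d/q\le D$, so with high probability we get a $d'$-layering of $G'$, where $d'=\lfloor(1+\delta)d/q\rfloor\le2D$. Apply Proposition~\ref{prop:pipeline} to $G'$. Since $q\le2d/D\le\delta d$, the number of colours used on $G$ is at most
\[
q\bigl((1+\delta)d'+1\bigr)\le\bigl((1+\delta)^2+\delta\bigr)(2+\delta)\alpha\le(2+8\delta)\alpha\le(2+\eps)\alpha .
\]
In both cases, the number of rounds is $O(\delta^{-2}L+D+\log n)=O(\eps^{-3}\log n)$.
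\end{proof}

\section{Faster colouring with $K\alpha$ colours}\label{s:tradeoff}

More colours allow fewer layers. Since Proposition~\ref{prop:pipeline} spends only $O(1)$ rounds per layer for constant $\delta$, this saving carries over to the running time.

\begin{theorem}\label{thm:tradeoff}
For every $3\le K\le n$ there is a randomised CONGEST algorithm that, with high probability, properly colours any $n$-vertex graph of arboricity at most $\alpha$ with at most $K\alpha$ colours in $O(\log_Kn)$ rounds.
\end{theorem}
\begin{proof}
If $K$ is at most a constant, use Theorem~\ref{thm:main} with $\eps=1/2$, noting that $\lfloor2.5\alpha\rfloor+1\le3\alpha$. So we may assume that $k=\lfloor K^{1/3}\rfloor$ exceeds any constant we need. Let $d=k\alpha$. Theorem~\ref{thm:layer} gives a $d$-layering with $L=O(\log_kn)$ layers. It suffices to use $k^3\alpha$ colours and $O(\log_kn)$ further rounds.

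\emph{Case $k\ge\ln n$.} Independent trials suffice, as in~\cite{GL17}. Let $t=\lceil(c+1)\log_kn\rceil$, which is at most $k$. Take $t$ disjoint palettes of size $kd$. In round $i$, every vertex announces a uniformly random colour from the $i$th palette. At the end, each vertex keeps a colour that it announced and none of its up-neighbours did. The colouring is proper, since one end of every edge is an up-neighbour of the other. A given vertex finds no such colour with probability at most $k^{-t}\le n^{-c-1}$. The number of colours is $tkd\le k^3\alpha$.

\emph{Case $k<\ln n$.} Here $\log^*n=O(\log_kn)$. Let
\[
D=\Bigl\lceil\frac{(c+2)\ln n}{\ln(k/e)}\Bigr\rceil=O(\log_kn).
\]
Note that $D\ge k/\ln k\ge\sqrt k$.

If $d\le D$, apply Proposition~\ref{prop:pipeline} with $\delta=1$. It uses $2d+1\le k^3\alpha$ colours. As $k\le d\le D$, it takes $O(\log_kn)$ rounds.

If $d>D$, apply Lemma~\ref{lem:reduction}(2) with $q=\lceil kd/D\rceil$. We get a $D$-layering of $G'$, except with probability at most $n(e/k)^D\le n^{-c-1}$. Apply Proposition~\ref{prop:pipeline} to $G'$ with $\delta=1$. As $D\ge\sqrt k$, it takes $O(\log_kn)$ rounds. The number of colours on $G$ is at most $q(2D+1)\le6kd\le k^3\alpha$.
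\end{proof}

\section{A matching lower bound}\label{s:lower}

Linial's argument~\cite{Lin92} runs an algorithm on a graph of large girth and large chromatic number. Asking for chromatic number above $K\alpha$ limits the girth to $O(\log_{K\alpha}n)$. We avoid this loss by starting with a graph whose parameters depend on $K$ rather than $K\alpha$, and replacing its vertices by cliques.

\begin{theorem}\label{thm:lower}
Let $K\ge2$ and $1\le\alpha\le n$. Suppose that an $r$-round randomised LOCAL algorithm properly colours every $n$-vertex graph of arboricity at most $\alpha$, from a fixed palette of at most $K\alpha$ colours, with probability at least $1-1/n$. Then
\[
r>\tfrac1{36}\log_K(n/\alpha)-3 .
\]
\end{theorem}

We need a quantitative form of the construction of Erd\H{o}s~\cite{Erd59}.

\begin{lemma}\label{lem:girth}
Let $k\ge1$, and let $g\ge3$ and $m$ be integers with $(32k^2)^g\le m/4$. There is a non-empty graph $F$ on at most $m$ vertices that has no cycle of length at most $g$, and in which every independent set has fewer than $|V(F)|/k$ vertices.
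\end{lemma}
\begin{proof}
Take a random graph on $m$ vertices with edge probability $p=32k^2/m$. Let $t=\lceil m/(2k)\rceil\ge2$. The probability that there is an independent set of size $t$ is at most $2^m\exp(-pt^2/4)\le2^me^{-2m}<1/2$. The expected number of cycles of length at most $g$ is at most $\sum_{i=3}^g(32k^2)^i/(2i)\le m/4$. So some outcome has no independent set of size $t$, and fewer than $m/2$ such cycles. Delete one vertex from each of them. More than $m/2$ vertices remain, and independent sets have size less than $m/(2k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $m=\lfloor\sqrt{n/\alpha}\rfloor$, and suppose that $(128K^2)^{2r+4}\le m/4$. Take $F$ from Lemma~\ref{lem:girth} with $k=2K$ and $g=2r+4$. Let $a=\lceil\alpha/2\rceil$. Replace each vertex $x$ of $F$ by a clique $C_x$ of size $a$, and join $C_x$ completely to $C_y$ whenever $xy\in E(F)$. This gives at most $am\le n$ vertices. Add isolated vertices to obtain an $n$-vertex graph $H$, fix identifiers, and run the algorithm on $H$.

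Let $S$ be a single vertex of $F$ or the two ends of an edge of $F$, and let $C_S=\bigcup_{x\in S}C_x$. The vertices within distance $r+1$ of $S$ induce a tree in $F$, since $F$ has no cycle of length at most $2r+4$. Let $H_S$ be obtained from $H$ by keeping only the edges among the cliques of this tree. Order these cliques by depth in the tree. Each vertex then has at most $2a-1\le\alpha$ earlier neighbours, so $H_S$ has arboricity at most $\alpha$.

Within $r$ rounds, the vertices of $C_S$ see the same in $H$ as in $H_S$. Their outputs therefore have the same joint distribution in both graphs. So, in $H$, the set $C_S$ fails to be properly coloured from the palette with probability at most $1/n$.

There are fewer than $m^2\le n$ choices of $S$. Hence, with positive probability, the union of the cliques is properly coloured with at most $K\alpha\le2Ka$ colours. But a colour class contains at most one vertex of each clique, and the cliques that it meets form an independent set of $F$. Each class thus has fewer than $|V(F)|/(2K)$ vertices, and the classes cannot cover all $a|V(F)|$ vertices. This is a contradiction.

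We conclude that $(128K^2)^{2r+4}>m/4\ge\frac18\sqrt{n/\alpha}$. Using $128K^2\le K^9$ and $8\le K^3$, we get $18r+39>\frac12\log_K(n/\alpha)$, and the theorem follows.
\end{proof}

For $\eps\le1$ we have $\lfloor(2+\eps)\alpha\rfloor+1\le4\alpha$. Taking $K=4$ shows that, for constant $\eps$, the running time in Theorem~\ref{thm:main} is optimal whenever $\alpha\le n^{0.99}$.

\appendix
\section{Randomised Reduction to Layerings of Low Degree}\label{app:reduction}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Fix a vertex $u$ and its class. Each of its at most $d$ up-neighbours joins that class independently with probability $1/q$. The number $X$ of up-neighbours of $u$ in $G'$ is therefore stochastically dominated by a binomial variable with parameters $d$ and $1/q$. The Chernoff bound gives
\[
\Pr[X>(1+\delta)d/q]\le\exp\bigl(-\delta^2d/(3q)\bigr),
\]
and a union bound over sets of $D$ up-neighbours gives
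\[
\Pr[X\ge D]\le\binom dDq^{-D}\le\Bigl(\frac{ed}{qD}\Bigr)^D .
\]
Summing over $u$ proves both bounds. Finally, colour each vertex of $G$ by the pair consisting of its class and its colour in $G'$. The ends of an edge of $G'$ differ in the second entry, and the ends of any other edge differ in the first.
\end{proof}

\begin{thebibliography}{ABBE19}

\bibitem[ABBE19]{ABBE19}
P.~Aboulker, M.~Bonamy, N.~Bousquet, and L.~Esperet.
Distributed coloring in sparse graphs with fewer colors.
\emph{Electron. J. Combin.}, 26(4), 2019.

\bibitem[BE10]{BE10}
L.~Barenboim and M.~Elkin.
Sublogarithmic distributed MIS algorithm for sparse graphs using Nash-Williams decomposition.
\emph{Distributed Comput.}, 22(5--6):363--379, 2010.

\bibitem[BE11]{BE11}
L.~Barenboim and M.~Elkin.
Deterministic distributed vertex coloring in polylogarithmic time.
\emph{J. ACM}, 58(5), 2011.

\bibitem[BE13]{BE13}
L.~Barenboim and M.~Elkin.
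\emph{Distributed Graph Coloring: Fundamentals and Recent Developments}.
Morgan \& Claypool, 2013.

\bibitem[BEK14]{BEK14}
L.~Barenboim, M.~Elkin, and F.~Kuhn.
Distributed $(\Delta+1)$-coloring in linear (in $\Delta$) time.
\emph{SIAM J. Comput.}, 43(1):72--95, 2014.

\bibitem[CLP18]{CLP18}
Y.-J.~Chang, W.~Li, and S.~Pettie.
An optimal distributed $(\Delta+1)$-coloring algorithm?
In \emph{STOC}, pages 445--456, 2018.

\bibitem[CNR23]{CNR23}
A.~B.~G.~Christiansen, K.~Nowicki, and E.~Rotenberg.
Improved dynamic colouring of sparse graphs.
In \emph{STOC}, pages 1201--1214, 2023. arXiv:2211.06858.

\bibitem[Erd59]{Erd59}
P.~Erd\H{o}s.
Graph theory and probability.
\emph{Canad. J. Math.}, 11:34--38, 1959.

\bibitem[FK26]{FK26}
M.~Fuchs and F.~Kuhn.
Distributed $(\Delta+1)$-coloring in $O(\sqrt\Delta+\log^*n)$ rounds.
arXiv:2610.16575, 2026.

\bibitem[GG24]{GG24}
M.~Ghaffari and C.~Grunau.
Dynamic $O(\text{arboricity})$ coloring in polylogarithmic worst-case time.
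In \emph{STOC}, 2024.

\bibitem[GG26]{GG26}
M.~Ghaffari and C.~Grunau.
Density-dependent graph orientation and coloring in scalable MPC.
arXiv:2603.10639, 2026.

\bibitem[Gha16]{Gha16}
M.~Ghaffari.
An improved distributed algorithm for maximal independent set.
In \emph{SODA}, 2016.

\bibitem[GK21]{GK21}
M.~Ghaffari and F.~Kuhn.
Deterministic distributed vertex coloring: simpler, faster, and without network decomposition.
In \emph{FOCS}, 2021.

\bibitem[GL17]{GL17}
M.~Ghaffari and C.~Lymouri.
Simple and near-optimal distributed coloring for sparse graphs.
In \emph{DISC}, pages 20:1--20:14, 2017.

\bibitem[KP11]{KP11}
K.~Kothapalli and S.~Pemmaraju.
Distributed graph coloring in a few rounds.
In \emph{PODC}, 2011.

\bibitem[Kuh09]{Kuh09}
F.~Kuhn.
Weak graph colorings: distributed algorithms and applications.
In \emph{SPAA}, 2009.

\bibitem[Lin92]{Lin92}
N.~Linial.
Locality in distributed graph algorithms.
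\emph{SIAM J. Comput.}, 21(1):193--201, 1992.

\bibitem[Mau21]{Mau21}
Y.~Maus.
Distributed graph coloring made easy.
In \emph{SPAA}, pages 362--372, 2021.

\bibitem[SJX13]{SJX13}
A.~Scott, P.~Jeavons, and L.~Xu.
Feedback from nature: an optimal distributed algorithm for maximal independent set selection.
In \emph{PODC}, 2013.

\bibitem[SW10]{SW10}
J.~Schneider and R.~Wattenhofer.
A new technique for distributed symmetry breaking.
In \emph{PODC}, 2010.

\bibitem[Upf84]{Upf84}
E.~Upfal.
Efficient schemes for parallel communication.
\emph{J. ACM}, 31(3):507--517, 1984.

\end{thebibliography}

\end{document}
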